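\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{A Short Analysis of Iterative Randomized Rounding\\ for Vector Bin Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
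\maketitle

\begin{abstract}
In {\sc $d$-Dimensional Vector Bin Packing} ($d$VBP), a collection of vectors in $(0,1]^d$ has to be split into as few bins as possible, with no bin exceeding $1$ in any coordinate. Kulik, Mnich and Shachnai (FOCS 2023) proved that iterative randomized rounding of the configuration LP attains the asymptotic ratio $1+\ln d-\chi(d)+\eps$, where $\chi(d)$ is positive for $d\ge2$ and tends rapidly to $0$.

We give a short proof of this theorem. The proof in fact yields the stronger ratio $H_d+\eps$, where $H_d=1+\frac12+\dots+\frac1d$. With one more page it also gives the second theorem of Kulik et al., the ratio $\frac43+\eps$ for $d=2$.

The analysis takes place in the dual of the configuration LP. We show that a constant number of vectors approximately dominate all dual solutions. This bounds the LP value of the unpacked items by a maximum of constantly many submodular functions, and for such functions the algorithm does at least as well as deleting items independently. What remains is a calculation about a single bin.
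\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

{\sc Bin Packing} asks for the least number of unit bins that can hold a given list of items. When items consume several resources at once, as do jobs that need both processor time and memory, one arrives at {\sc $d$-Dimensional Vector Bin Packing} ($d$VBP). An instance $(I,v)$ consists of a finite set $I$ of items and their volumes $v:I\to(0,1]^d$. A \emph{configuration} is a set $C\subseteq I$ with $v_t(C)=\sum_{i\in C}v_t(i)\le1$ for $t=1,\dots,d$. A \emph{solution} is a cover of $I$ by configurations, also called bins, and $\OPT$ is the least number of bins in a solution.

Throughout, $d$ is a fixed constant. A \emph{randomized asymptotic $\alpha$-approximation} is a polynomial-time algorithm that always outputs a solution and, with constant probability, uses at most $\alpha\cdot\OPT+o(\OPT)$ bins.

Bansal, Caprara and Sviridenko~\cite{BCS} obtained the ratio $1+\ln d+\eps$ with their \emph{Round\&Approx} framework. The main theorem of Kulik, Mnich and Shachnai~\cite{KMS} lowers this ratio by
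\[
 \chi(d)=\Big(\tfrac12\ln d+d^{-1/2}-1\Big)\Big(1-d^{-1/(2d)}\Big)^{d},
\]
which is positive for every $d\ge2$ (and is $0$ for $d=1$). Their algorithm is easy to state, but its analysis is long.

\subsection{Our Contribution}

We give a short analysis, which also leads to a better ratio. Let $H_d=\sum_{r=1}^d\frac1r$.

\begin{thm}\label{thm:harmonic}
For every $d\ge1$ and $\eps>0$, $d$VBP has a randomized asymptotic $(H_d+\eps)$-approximation.
\end{thm}

An elementary estimate shows that $H_d\le1+\ln d-\chi(d)$, and so the main theorem of~\cite{KMS} follows.

\begin{cor}[{\cite[Theorem 1.1]{KMS}}]\label{cor:kms}
For every $d\ge1$ and $\eps>0$, $d$VBP has a randomized asymptotic $(1+\ln d-\chi(d)+\eps)$-approximation.
\end{cor}

The same lemmas give a short proof of the two-dimensional result of that paper.

\begin{thm}[{\cite[Theorem 1.2]{KMS}}]\label{thm:two}
For every $\eps>0$, $2$VBP has a randomized asymptotic $(\frac43+\eps)$-approximation.
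\end{thm}

Table~\ref{tab} compares the ratios. Since $H_d<\ln d+0.578+\frac1{2d}$, our gain over $1+\ln d$ does not vanish as $d$ grows. To our knowledge, Theorem~\ref{thm:harmonic} improves the best known ratio for every $d\ge3$.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lcccc}
\toprule
Reference & $d=2$ & $d=3$ & $d=4$ & general $d$\\
\midrule
\cite{FL}  & $2$ & $3$ & $4$ & $d$\\
\cite{BCS} & $\approx1.6931$ & $\approx2.0986$ & $\approx2.3863$ & $1+\ln d$\\
\cite{BEK} & $3/2$ & $2$ & $5/2$ & $(d+1)/2$\\
\cite{KMS} & $4/3$ & $\approx2.0980$ & $\approx2.3862$ & $1+\ln d-\chi(d)$\\
\textbf{This paper} & $4/3$ & $11/6\approx1.8333$ & $25/12\approx2.0833$ & $H_d$\\
\bottomrule
\end{tabular}
\caption{Asymptotic approximation ratios for $d$VBP, each up to an additive $\eps$.}\label{tab}
\end{table}

\subsection{Related Work}

Fernandez de la Vega and Lueker~\cite{FL} introduced linear grouping. With it they obtained an asymptotic approximation scheme for $d=1$, and the ratio $d+\eps$ in general. Karmarkar and Karp~\cite{KK} rounded the one-dimensional configuration LP iteratively and deterministically. The first logarithmic ratio for $d$VBP is due to Chekuri and Khanna~\cite{CK}. Unless $\mathsf P=\mathsf{NP}$, there is no asymptotic approximation scheme for $d=2$~\cite{Ray}, and the ratio must grow as $\Omega(\log d)$~\cite{Sandeep}.

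Round\&Approx~\cite{BCS} samples bins from a single LP solution and hands the remaining items to a \emph{subset-oblivious} algorithm, whose cost on any subset is governed by constantly many weight vectors. Bansal, Eli\'a\v s and Khan~\cite{BEK} showed that spare room in $d-1$ dimensions is enough to round the items. They also handled bins with two large items by guessing how many items of each class are matched. We use both ideas. Their paper claims further ratios, which are omitted from Table~\ref{tab} because of the error identified in~\cite[Appendix A]{KMS}.

The closest work is~\cite{KMS}. The idea of re-solving the LP between rounds of sampling comes from there, as does the insight that a bin of the optimum becomes cheap once a few of its items are gone. In two dimensions we also follow its plan of matching first, and its accounting of touched and untouched bins. Doron-Arad, Kulik and Shachnai~\cite{DKS} later carried the method over to a knapsack problem. Our probabilistic argument uses the multilinear extension of Calinescu, Chekuri, P\'al and Vondr\'ak~\cite{CCPV}.

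\subsection{The Algorithm}

Let $\cC$ be the set of configurations. For $S\subseteq I$, the \emph{configuration LP} and its value are
\[
 \LP(S)=\min\Big\{\ \|x\|=\sum_{C\in\cC}x_C\ \Big|\ x\in\R^{\cC}_{\ge0},\ \ \sum_{C\ni i}x_C\ge1\ \text{ for all } i\in S\ \Big\}.
\]
As in~\cite{KMS}, we rely on the following standard result.

\begin{fact}[\cite{BCS}]\label{fact:lp}
For fixed $d$ and $\delta>0$, a feasible $x$ with $\|x\|\le(1+\delta)\LP(S)$ can be computed in polynomial time, as a list of its nonzero entries.
\end{fact}

We may assume that $x_C\le1$ for all $C$. Algorithm~\ref{alg:round} is the algorithm of~\cite{KMS} with one change: it tosses a separate coin for each configuration, rather than drawing a prescribed number of configurations. It runs in polynomial time and always packs all of $S_0$. For Theorem~\ref{thm:harmonic} we take $S_0=I$.

\begin{algorithm}[h]
\DontPrintSemicolon
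\SetKwInOut{Par}{Parameters}\SetKwInOut{In}{Input}
\Par{$\delta\le\frac1{10d}$ with $\delta^{-1}\in\mathbb N$, and $k=\lceil\delta^{-1}\ln\delta^{-1}\rceil$.}
\In{An instance $(I,v)$ and a set $S_0\subseteq I$.}
\For{$j=1,\dots,k$}{
 Compute a $(1+\delta)$-approximate solution $x^j$ of $\LP(S_{j-1})$.\;
 Independently for each $C$, open $C$ as a bin with probability $\delta x^j_C$.\;
 Let $S_j$ consist of the items of $S_{j-1}$ that lie in no opened bin.\;
}
Pack $S_k$ by Next-Fit, and return all bins.\;
\caption{\textsf{Iterative Randomized Rounding}}\label{alg:round}
\end{algorithm}

\subsection{The Algorithm for $2$VBP}

For $d=2$ we first remove some bins that hold two large items each. The large items are divided into constantly many \emph{types}, which are defined in Section~\ref{sec:two}. By a \emph{matching} we mean a family of disjoint configurations, each consisting of two large items.

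\begin{algorithm}[h]
\DontPrintSemicolon
\ForEach{choice of integers $0\le n_\tau\le|\tau|$, one for each type $\tau$}{
 Look for a matching $M$ that covers exactly $n_\tau$ items of each type $\tau$.\label{line:match}\;
 If there is one, record $M$ together with the output of Algorithm~\ref{alg:round} on $S_0=I\setminus\bigcup M$.\;
}
Return the smallest recorded solution.\;
\caption{\textsf{Guess, Match and Round}}\label{alg:match}
\end{algorithm}

Line~\ref{line:match} is an ordinary perfect matching problem. Join two large items if together they form a configuration. For each type $\tau$, add $|\tau|-n_\tau$ new vertices adjacent precisely to the items of $\tau$. This graph has a perfect matching if and only if the required $M$ exists, and Edmonds' algorithm~\cite{Edmonds} finds one in polynomial time. The loop has polynomially many passes, and the pass with all $n_\tau=0$ always records a solution.

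\subsection{Technical Contribution}

Suppose the LP value of the unpacked items is at most $f(p)$ at the time when each item is still unpacked with probability $p$. Then Algorithm~\ref{alg:round} opens about $\int_0^1f(p)\,\frac{dp}p$ bins. The ratio $1+\ln d$ corresponds to $f(p)=\min\{1,dp\}\cdot\OPT$. We prove that one may take
\[
 f(p)=\big(1-(1-p)^d\big)\cdot\OPT,
\]
whose integral is $H_d\cdot\OPT$.

In~\cite{KMS} the LP value is bounded by constructing packings of the unpacked items. This involves the subset-oblivious algorithm of~\cite{BCS}, a rearranged optimal solution, a classification of bins into types, and a nested induction with concentration bounds that counts the bins that have become cheap. We bound dual solutions instead, and need none of these. A bin $B$ of the optimum contributes $\min\{1,y(B\cap S)\}$ to our bound for a set $S$, where $y$ is one of constantly many weight vectors. This expression is submodular in $S$, so a single lemma lets us treat the items as independent. The state of individual bins never has to be tracked.

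For $d=2$, the perfect matching computation replaces the Matching Configuration LP of~\cite{KMS}, the nested ellipsoid algorithm that solves it, and the dependent rounding of its solution. No second structural lemma is needed.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states two lemmas about the sampling process. Section~\ref{sec:d} proves Theorem~\ref{thm:harmonic} and Corollary~\ref{cor:kms}. Section~\ref{sec:two}, on which these do not depend, proves Theorem~\ref{thm:two}. The two lemmas are proved in Section~\ref{sec:prob}, and Section~\ref{sec:disc} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Fix a nonempty instance, let $m=\OPT$, and fix a partition of $I$ into configurations $B_1,\dots,B_m$. Constants in $O(\cdot)$ depend only on $d$, and constants in $O_\delta(\cdot)$ depend only on $d$ and $\delta$. We write
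\[
 a\lesssim b\qquad\text{to mean}\qquad a\le b+O(\delta)\,m+O_\delta(1).
\]
Note that $O_\delta(\sqrt m)\lesssim0$. For $w\in\R^I$ and $S\subseteq I$, let $w(S)=\sum_{i\in S}w_i$. We also use $a^+=\max\{a,0\}$.

The \emph{size} of an item $i$ is $s_i=\max_tv_t(i)$. The item is \emph{small} if $s_i\le\delta$, and \emph{large} otherwise. Every set of total size at most $1$ is a configuration. Every configuration has total size at most $d$, so $s(I)\le dm$. Next-Fit, which starts a new bin whenever the next item does not fit in the current one, packs a set $S$ into at most $2s(S)+1$ bins, because any two consecutive bins have total size above $1$.

Let $\cD=\{w\in\R^I_{\ge0}\mid w(C)\le1\text{ for all }C\in\cC\}$. By LP duality,
\begin{equation}\label{eq:dual}
 \LP(S)=\max_{w\in\cD}w(S)\le m .
\end{equation}

\subsection{The Sampling Process}

Put $p_j=e^{-\delta j}$. Given the earlier iterations, an item $i\in S_{j-1}$ survives iteration $j$ of Algorithm~\ref{alg:round} with probability
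\begin{equation}\label{eq:survive}
 \prod_{C\ni i}\big(1-\delta x^j_C\big)\le e^{-\delta}.
\end{equation}
Thus $\Pr(i\in S_j)\le p_j$. These events are far from independent, but the next lemma lets us ignore this. Let $S[p]$ be the random subset of $S$ that keeps each item independently with probability $p$.

\begin{lemma}\label{lem:sample}
Let $\cG$ be a finite family of monotone submodular functions on $2^I$ such that $g(S)-g(S\setminus C)\le c$ for all $g\in\cG$, $S\subseteq I$ and $C\in\cC$. Then for $0\le j\le k$,
\[
 \E\Big[\max_{g\in\cG}g(S_j)\Big]\ \le\ \max_{g\in\cG}\E\big[g(S_0[p_j])\big]+c\sqrt{|\cG|\,k\,m}.
\]
\end{lemma}

The second lemma adds up the cost of the iterations.

\begin{lemma}\label{lem:sum}
Let $f:[0,1]\to[0,2m]$ be nondecreasing, and suppose that $\E[\LP(S_j)]\lesssim f(p_j)$ for $0\le j<k$. Then the expected number of bins used by Algorithm~\ref{alg:round} is at most
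\[
 \int_0^1f(p)\,\frac{dp}{p}+O(\delta\ln\delta^{-1})\,m+O_\delta(1).
\]
\end{lemma}

Both lemmas are proved in Section~\ref{sec:prob}. Bounds on the expectation suffice for our theorems. By Markov's inequality, a run uses at most $1+\eps$ times the expected number of bins with probability at least $\eps/(1+\eps)$, and taking the best of $O(1/\eps)$ runs raises this probability to $\frac12$.

\section{Asymptotic $(H_d+\eps)$-Approximation for $d$VBP}\label{sec:d}

We replace the polytope $\cD$ in~\eqref{eq:dual} by a set of constant size.

\begin{defn}
A \emph{net} is a set $\cY$ of $O_\delta(1)$ vectors $y\in\R^I$, each with $0\le y_i\le s_i/\delta$ for all $i$, such that for every $w\in\cD$ some $y\in\cY$ satisfies $\sum_{i\in I}(w_i-y_i)^+\lesssim0$.
\end{defn}

The vectors of a net need not lie in $\cD$. We can, however, make them nearly feasible on configurations that have a little room. Say that a configuration $C$ \emph{has slack} if $v_t(C)\le1-\delta$ for $t=1,\dots,d-1$. Nothing is required of the last dimension.

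\begin{lemma}[Structural Property]\label{lem:net}
There are a net $\cY$ and a partition of $I$ into $O_\delta(1)$ \emph{blocks}, each containing only small or only large items, such that every $y\in\cY$ satisfies:
\begin{enumerate}
\item[(i)] $y(C)\le1+2d\delta$ for every configuration $C$ that has slack;
\item[(ii)] $y_i\le2s_i$ for every small item $i$, and on each block of large items $y$ is constant and at most $1$.
\end{enumerate}
The blocks can be computed in polynomial time.
\end{lemma}

We prove Lemma~\ref{lem:net} in Section~\ref{sec:structure}. Property~(ii) and the computation of the blocks will matter only for $d=2$.

\subsection{Proof of Theorem~\ref{thm:harmonic}}

The first step reduces the analysis to single bins with independent items.

\begin{lemma}\label{lem:lp}
For every net $\cY$ and $0\le j\le k$,
\[
 \E[\LP(S_j)]\ \lesssim\ \max_{y\in\cY}\ \sum_{b=1}^m\E\Big[\min\big\{1,\ y(B_b\cap S_0[p_j])\big\}\Big].
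\]
\end{lemma}

\begin{proof}
Let $g_y(S)=\sum_b\min\{1,y(B_b\cap S)\}$. For $w\in\cD$ we have $w(B_b\cap S)\le1$, and hence
\[
 w(B_b\cap S)\le\min\{1,y(B_b\cap S)\}+\sum_{i\in B_b}(w_i-y_i)^+ .
\]
Summing over $b$ and using~\eqref{eq:dual} gives $\LP(S)\lesssim\max_{y\in\cY}g_y(S)$ for every $S$. Each $g_y$ is monotone and submodular, and $g_y(S)-g_y(S\setminus C)\le y(C)\le d/\delta$ for $C\in\cC$. Now apply Lemma~\ref{lem:sample}, whose error term is $O_\delta(\sqrt m)$.
\end{proof}

The second step is the calculation for one bin.

\begin{lemma}\label{lem:bin}
Let $\cY$ be the net of Lemma~\ref{lem:net}. For all $y\in\cY$, $B\in\cC$ and $p\in[0,1]$,
\[
 \E\big[\min\{1,y(B[p])\}\big]\le1-(1-p)^d+O(\delta).
\]
\end{lemma}

\begin{proof}
For each $t<d$, choose an item $i\in B$ with $v_t(i)>\delta$ if there is one. Let $W$ be the set of chosen items, so that $|W|\le d-1$, and let $R=B\setminus W$.

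We claim that $y(R)\le1+O(\delta)$. Consider any $t<d$ with $v_t(R)>1-\delta$. No item was chosen for $t$, so $v_t(i)\le\delta$ for all $i\in R$. Grouping items greedily, we find at least $\frac{1-2\delta}{2\delta}\ge\frac1{4\delta}$ disjoint subsets of $R$ whose volume in dimension $t$ lies in $[\delta,2\delta)$. One of them, say $D_t$, has $y(D_t)\le4\delta\,y(R)$. Deleting all these sets $D_t$ from $R$ leaves a configuration that has slack. By~(i), $(1-4d\delta)\,y(R)\le1+2d\delta$, which proves the claim.

The set $B[p]$ misses $W$ with probability $\pi=(1-p)^{|W|}\ge(1-p)^{d-1}$. Conditioned on this event, $y(B[p])$ has expectation $p\,y(R)$. So the quantity to be bounded is at most
\[
 (1-\pi)+\pi p\,y(R)\ \le\ 1-\pi(1-p)+O(\delta)\ \le\ 1-(1-p)^d+O(\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harmonic}]
Run Algorithm~\ref{alg:round} with $S_0=I$. By Lemmas~\ref{lem:lp} and~\ref{lem:bin},
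\begin{equation}\label{eq:main}
 \E[\LP(S_j)]\lesssim\big(1-(1-p_j)^d\big)\,m .
\end{equation}
Moreover,
\[
 \int_0^1\big(1-(1-p)^d\big)\frac{dp}p=\sum_{r=0}^{d-1}\int_0^1(1-p)^r\,dp=H_d .
\]
By Lemma~\ref{lem:sum}, the algorithm uses at most $\big(H_d+O(\delta\ln\delta^{-1})\big)m+O_\delta(1)$ bins in expectation. It remains to take $\delta$ small enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kms}]
For $\beta\ge1$, let $\chi(\beta,d)=\big(\frac12\ln\beta+\beta^{-1/2}-1\big)\big(1-\beta^{-1/(2d)}\big)^d$. Splitting the range of integration at $1/\beta$, we get
\begin{equation}\label{eq:chi}
\begin{aligned}
 \int_0^1\min\big\{\beta p,\ 1-(1-p)^d\big\}\frac{dp}p
 &\le1+\ln\beta-\int_{1/\beta}^{1/\sqrt\beta}(1-p)^d\,\frac{dp}p\\
 &\le1+\ln\beta-\tfrac12\ln\beta\cdot\big(1-\beta^{-1/2}\big)^d\ \le\ 1+\ln\beta-\chi(\beta,d).
\end{aligned}
\end{equation}
The last step uses $\beta^{-1/2}\le\beta^{-1/(2d)}\le1$. For $\beta=d$ the left side equals $H_d$, because $1-(1-p)^d\le dp$. Hence $H_d\le1+\ln d-\chi(d)$, and Theorem~\ref{thm:harmonic} applies.
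\end{proof}

\begin{remark}
The comparison with Round\&Approx in~\cite[Theorem 1.5]{KMS} also holds for Algorithm~\ref{alg:round}. By definition, a $\beta$-subset oblivious algorithm provides constantly many vectors $u\ge0$ such that $u(I)\le m$, the values $u(C)$ for $C\in\cC$ are bounded by a constant, and every $S\subseteq I$ can be packed into $\lesssim\beta\max_uu(S)$ bins. (The constants may now depend on that algorithm.) Lemma~\ref{lem:sample}, applied to these linear functions, gives $\E[\LP(S_j)]\lesssim\beta p_jm$. Together with~\eqref{eq:main}, \eqref{eq:chi} and Lemma~\ref{lem:sum}, this yields the ratio $1+\ln\beta-\chi(\beta,d)+\eps$.
\end{remark}

\subsection{The Structural Property}\label{sec:structure}

The idea is to sort similar items by their last coordinate, in the spirit of~\cite{FL,BEK}. Given $w\in\cD$, we assign to an item the highest weight per unit of mass that is common among the items before it. In a configuration that has slack, all items can be exchanged for such earlier items, and this gives~(i).

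\begin{proof}[Proof of Lemma~\ref{lem:net}]
\emph{The blocks.} Give item $i$ the \emph{mass} $\mu_i=\min\{s_i,\delta\}$, and let $u(i)=v(i)/\mu_i\in(0,1/\delta]^d$. Every configuration has mass at most $d$, and $\mu(I)\le dm$. Put two items in the same \emph{class} if they are both small or both large, and they have the same value of $\lceil d\,u_t/\delta\rceil$ for each $t<d$. There are at most $N=2(d/\delta^2)^{d-1}$ classes. Sort each class by nondecreasing $u_d$. If $i'$ precedes $i$ in a class, then
\begin{equation}\label{eq:order}
 u_t(i')\le u_t(i)+\delta/d\quad(t<d),\qquad\qquad u_d(i')\le u_d(i).
\end{equation}
Let $\theta=\delta^4\mu(I)/N$. Cut each class into consecutive blocks, closing a block as soon as its mass reaches $\theta$. Every block has mass at most $\theta+\delta$, and there are at most $N+N\delta^{-4}$ blocks.

Let $\cY$ consist of the vectors $y$ that satisfy (i) and (ii), and for which $y_i/\mu_i$ is constant on each block with a value in $\{0,\delta,2\delta,\dots,1/\delta\}$. Then $|\cY|=O_\delta(1)$ and $y_i\le s_i/\delta$. Given $w\in\cD$, we must find $y\in\cY$ with $\sum_i(w_i-y_i)^+\lesssim0$.

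\medskip\noindent
\emph{Rounding $w$.} Let $Z$ be the set of small items with $w_i>2s_i$. If $s(Z)>1$, then $Z$ has a subset of size in $(1-\delta,1]$, which is a configuration of weight above $1$. So $s(Z)\le1$, and therefore $w(Z)\le1$.

Define the \emph{level} $\lambda_i$ to be $0$ for $i\in Z$, and otherwise to be $w_i/\mu_i$ rounded down to a multiple of $\delta$. Small items have level at most $2$. Large items have level at most $1/\delta$, since $w_i\le1$. The vector $w'$ with $w'_i=\lambda_i\mu_i$ satisfies $w'\le w$ and $w(I)-w'(I)\le1+\delta\mu(I)\lesssim0$.

\medskip\noindent
\emph{The vector $y$.} Call a level $\lambda>0$ \emph{available} at a block $T$ if the items of level $\lambda$ in the earlier blocks of the same class have total mass at least $d$. For $i\in T$, set $y_i=\lambda\mu_i$, where $\lambda$ is the largest level available at $T$, or $0$ if there is none. The bounds on the levels give~(ii).

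If $y_i<w'_i$, then $\lambda_i$ is positive and is not available at the block of $i$. For a fixed class and level, the items of this kind have mass at most $d+\theta+\delta$, since those outside the last block containing one of them have mass below $d$. There are at most $N\delta^{-2}$ pairs of a class and a positive level, and $w'_i\le\mu_i/\delta$. Hence
\[
 \sum_i(w'_i-y_i)^+\le N\delta^{-3}(d+\theta+\delta)=\delta\mu(I)+O_\delta(1)\lesssim0,
\]
and so $\sum_i(w_i-y_i)^+\lesssim0$ as well.

\medskip\noindent
\emph{Proof of (i).} Let $C$ have slack. Group the items $i\in C$ with $y_i>0$ by their class and by the value $y_i/\mu_i$. Consider a group $Q$ with value $\lambda$. The level $\lambda$ is available at the first block that meets $Q$, so the items of level $\lambda$ that precede all of $Q$ in its class have mass at least $d\ge\mu(Q)$. Take fractions $\xi_{i'}\in[0,1]$ of these items with $\sum\xi_{i'}\mu_{i'}=\mu(Q)$. In a class of large items all masses equal $\delta$, so there we take $\xi_{i'}\in\{0,1\}$.

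Different groups draw on different pairs of a class and a level, and hence on disjoint sets of items. We thus obtain a vector $\xi\in[0,1]^I$, integral on large items, with $\sum_i\xi_iw'_i=y(C)$. By~\eqref{eq:order}, replacing a group $Q$ adds at most $\mu(Q)\delta/d$ to the volume in each dimension $t<d$, and adds nothing in dimension $d$. Since $\mu(C)\le d$ and $C$ has slack,
\[
 \sum_i\xi_iv_t(i)\le1\qquad(t=1,\dots,d).
\]
Keep $\xi$ fixed on the large items, and maximize $\sum_i\xi_iw'_i$ over the entries $\xi_i\in[0,1]$ of the small items, subject to these $d$ constraints. An optimal vertex has at most $d$ fractional entries, and each belongs to a small item, for which $w'_i\le2\delta$. The items with $\xi_i=1$ form a configuration, so their $w'$-weight is at most $1$. Therefore $y(C)\le1+2d\delta$.
\end{proof}

\section{Asymptotic $(\frac43+\eps)$-Approximation for $2$VBP}\label{sec:two}

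Let $d=2$. Apply Lemma~\ref{lem:net} twice, the second time with the two dimensions exchanged. The \emph{types} used by Algorithm~\ref{alg:match} are the nonempty intersections of a block of large items from the first partition with one from the second.

Let $\cY$ consist of all coordinatewise minima of a vector from the first net and a vector from the second. This is again a net, because $(a-\min\{b,b'\})^+\le(a-b)^++(a-b')^+$. Call a configuration $C$ \emph{loose} if $v_1(C)\le1-\delta$ or $v_2(C)\le1-\delta$. Every $y\in\cY$ satisfies $y(C)\le1+4\delta$ for loose $C$, satisfies $y_i\le2s_i$ for small $i$, and is constant and at most $1$ on each type.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
\emph{Classifying the bins.} From each optimal bin $B_b$, delete small items one at a time until the bin is loose or has no small item left. Let $A_b$ be what remains. Before the last deletion, the deleted items had volume below $\delta$ in both dimensions. Thus $s(B_b\setminus A_b)\le3\delta$, and $y(B_b\setminus A_b)\le6\delta$ for all $y\in\cY$. There are three cases.
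\begin{itemize}
\item The bin is \emph{easy} if $A_b$ is loose or is a single item. Then $y(A_b)\le1+4\delta$.
\item It is a \emph{pair} if $A_b$ is not loose and consists of two large items.
\item It is \emph{hard} if $A_b$ is not loose and consists of $h_b\ge3$ large items. Then $A_b\setminus\{i\}$ is loose for every $i\in A_b$. Summing over $i$ gives $y(A_b)\le(1+4\delta)\frac{h_b}{h_b-1}$.
\end{itemize}

\noindent
\emph{The right guess.} The sets $A_b$ of the pairs form a matching $M^*$. Consider the pass of Algorithm~\ref{alg:match} in which each $n_\tau$ is the number of items of type $\tau$ covered by $M^*$. This pass finds a matching $M$ with $|M|=|M^*|$. Every $y\in\cY$ is constant on types, so $y(\bigcup M)=y(\bigcup M^*)$. Consequently,
\begin{equation}\label{eq:S0}
 y(S_0)\le\sum_{b\text{ easy or hard}}y(A_b)+6\delta m .
\end{equation}
A hard bin is \emph{untouched} if $A_b\subseteq S_0$, and \emph{touched} otherwise. At most $2|M|$ bins are touched.

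\medskip\noindent
\emph{The LP value.} The term $\min\{1,y(B_b\cap S)\}$ is always at most $y(B_b\cap S)$. When $A_b\subseteq S$, it is also at most $y(B_b\cap S)+1-y(A_b)$. For an untouched bin and $S=S_0[p]$, the event $A_b\subseteq S$ has probability $p^{h_b}$. Hence
\[
 \sum_b\E\Big[\min\big\{1,y(B_b\cap S_0[p])\big\}\Big]\le p\,y(S_0)+\sum_{b\text{ untouched}}p^{h_b}\big(1-y(A_b)\big).
\]
Substitute~\eqref{eq:S0}. An easy or touched bin then contributes $p\,y(A_b)$, and an untouched bin contributes $p^{h_b}+(p-p^{h_b})\,y(A_b)$. By the bounds on $y(A_b)$, the total is at most $\sum_bf_b(p)+O(\delta)m$, where $f_b$ is as follows (with $h=h_b$).
\[
\renewcommand{\arraystretch}{2}
\begin{array}{c|cccc}
 &\text{pair}&\text{easy}&\text{untouched}&\text{touched}\\ \hline
 f_b(p)&0&p&\dfrac{hp-p^h}{h-1}&\dfrac{hp}{h-1}\\
 \displaystyle\int_0^1f_b(p)\,\frac{dp}p&0&1&\quad\dfrac{h+1}h\le\dfrac43\quad&\dfrac h{h-1}\le\dfrac43+\dfrac16
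\end{array}
\]
The function $f=\sum_bf_b$ does not depend on $y$, is nondecreasing on $[0,1]$, and is at most $2m$. By Lemma~\ref{lem:lp}, $\E[\LP(S_j)]\lesssim f(p_j)$. Finally,
\[
 |M|+\int_0^1f(p)\,\frac{dp}p\ \le\ |M|+\frac43\big(m-|M|\big)+\frac16\cdot2|M|\ =\ \frac43\,m .
\]
By Lemma~\ref{lem:sum}, the solution recorded in this pass has expected size at most $\big(\frac43+O(\delta\ln\delta^{-1})\big)m+O_\delta(1)$. The returned solution is no larger, and the theorem follows by taking $\delta$ small enough.
\end{proof}

\section{Basic Probabilistic Tools}\label{sec:prob}

It remains to prove the two lemmas of Section~\ref{sec:prelim}.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Fix $j$ and $g\in\cG$. For $q\in[0,1]^I$, let $G(q)$ be the expected value of $g$ on a random set that contains each item $i$ independently with probability $q_i$. The function $G$ is multilinear. Its first partial derivatives are nonnegative because $g$ is monotone, and its second partial derivatives are nonpositive because $g$ is submodular. So $G$ is nondecreasing, and it is concave along every nonnegative direction~\cite{CCPV}.

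Reveal the coins of iterations $1,\dots,j$ one at a time, and maintain a vector $q$, initially $p_j\one_{S_0}$. During iteration $r$, let $q_i=0$ if $i\notin S_0$ or $i$ is already packed, and otherwise let
\[
 q_i=p_{j-r}\prod_C\big(1-\delta x^r_C\big),
\]
where $C$ ranges over the configurations containing $i$ whose coins in this iteration are still hidden. At the end of iteration $r$ we have $q=p_{j-r}\one_{S_r}$. At its start, \eqref{eq:survive} gives $q\le p_{j-r+1}\one_{S_{r-1}}$. Thus $G(q)$ does not increase when an iteration begins, and its final value is $g(S_j)$.

Consider the coin of a configuration $C$, and let $\pi=\delta x^r_C$. With probability $1-\pi$ it changes $q$ to the vector $q^1$ in which the coordinates in $C$ are divided by $1-\pi$. With probability $\pi$ it changes $q$ to the vector $q^0$ in which these coordinates are $0$. We have $q=\pi q^0+(1-\pi)q^1$ and $q^0\le q^1$. By concavity, the conditional expectation of the new value of $G$ is at most $G(q)$. By hypothesis $0\le G(q^1)-G(q^0)\le c$, so the conditional variance of the new value is at most $\pi c^2$.

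Let $\Delta_g$ be the sum, over all coins, of the new value of $G$ minus its conditional expectation. Then
\[
 g(S_j)\le G(p_j\one_{S_0})+\Delta_g=\E\big[g(S_0[p_j])\big]+\Delta_g .
\]
The terms of $\Delta_g$ are martingale differences, so $\E[\Delta_g^2]\le c^2\sum_{r\le j}\delta\,\E\|x^r\|\le c^2km$. The lemma follows from $\E[\max_g\Delta_g]\le\big(\sum_g\E[\Delta_g^2]\big)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
The expected number of bins opened in iteration $j+1$ is $\delta\,\E\|x^{j+1}\|$, and
\[
 \E\|x^{j+1}\|\le\E[\LP(S_j)]+\delta m\lesssim f(p_j).
\]
Since $\delta k=O(\ln\delta^{-1})$, the error terms add up to $O(\delta\ln\delta^{-1})m+O_\delta(1)$. For $j\ge1$, monotonicity gives $\delta f(p_j)\le\int_{p_j}^{p_{j-1}}f(p)\frac{dp}p$, while $\delta f(p_0)\le2\delta m$. Lastly, Next-Fit uses at most $2p_k\,s(I)+1\le2d\delta m+1$ bins in expectation.
\end{proof}

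\section{Discussion}\label{sec:disc}

The number $H_d$ comes from Lemma~\ref{lem:bin}. As far as the dual is concerned, a bin is no worse than a set of $d$ items: $d-1$ actual items, and a remainder of weight about $1$. The ratio accordingly coincides with the classical greedy bound for covering by sets of $d$ elements~\cite{Lovasz}.

We do not know whether $H_d$ is tight for Algorithm~\ref{alg:round}. For $d=2$, the matching phase lowers the bound from $\frac32$ to $\frac43$, and it is natural to ask whether a similar phase helps for $d\ge3$. We have made no attempt to optimize the additive term $O_\delta(1)$, or the exponent in the running time of Algorithm~\ref{alg:match}.

\end{document}
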